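\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\divi}{div}

\title[Approximation by subvarieties]{Approximation by subvarieties and a converse to the arithmetic B\'ezout inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
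We prove the conjecture of Laurent and Roy on the approximation of a point of $\C^n$ by subvarieties defined over $\Q$, in every dimension and codimension, with independent bounds on degree and height. The main ingredient is a converse to the arithmetic B\'ezout inequality: every variety is a component of an intersection of hypersurfaces for which that inequality is sharp up to a constant. We further determine the order of an arithmetic Hilbert function in every degree.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Many proofs of algebraic independence compare two estimates for the distance from a point $\theta\in\C^n$ to varieties defined over $\Q$. The first is a lower bound, which uses the origin of $\theta$. The second is an upper bound, which should hold for every $\theta$. The box principle suggests what the upper bound ought to be, since it gives integer polynomials of degree and logarithmic height at most $T$ whose value at $\theta$ is at most $\exp(-cT^{n+1})$. If $n-k$ of these polynomials met transversally near $\theta$, they would define a $k$-dimensional variety, of degree and height $O(T^{n-k})$, at about this distance from $\theta$.

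The box principle gives no control of transversality. Laurent and Roy conjectured that such varieties exist all the same, for every $k$ and for infinitely many $T$; see \cite[Conjecture 4.13]{Wal}. The goal of this article is to prove their conjecture.

The earlier work closest to ours concerns the two extreme dimensions. Approximation by hypersurfaces was studied by Laurent--Roy \cite{LR2}. For approximation by points, the case of transcendence degree one is due to Roy--Waldschmidt \cite{RW} and Laurent--Roy \cite{LR1}. Philippon \cite{Ph2} conjectured a uniform statement for points and proved it in low dimension. He also considered cycles of higher dimension, with an algebraic distance that can be small without any point of the cycle being comparably close to $\theta$. The main theorem of a preprint of Massold \cite{Ma3} gives approximation by points in any transcendence degree, for infinitely many values of the degree bound and with a height bound proportional to it.

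Our concern is the intermediate dimensions. We reach them from below, by asking for the smallest variety of a given dimension that contains a given algebraic point. For hypersurfaces, this is the question answered by Siegel's lemma. We answer it in every codimension.

\subsection*{Main results}

A \emph{variety} will be an integral closed subscheme of $\A^n_\Q$, not necessarily geometrically irreducible. We write $\deg Z$ and $h(Z)$ for the degree and the Fubini--Study height of its projective closure. The height is not divided by the degree.

\begin{theorem}\label{thm:approx}
Let $\theta\in\C^n$ generate a field of transcendence degree $t\geq1$ over $\Q$. There is a constant $C=C(\theta)>0$ with the following property. Let $(D_\nu)$ and $(T_\nu)$ be nondecreasing sequences of real numbers with
$$1\leq D_\nu\leq T_\nu,\qquad D_{\nu+1}\leq 2D_\nu,\qquad T_{\nu+1}\leq 2T_\nu,\qquad T_\nu\to\infty.$$
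Then for infinitely many $\nu$ there are varieties $Z_0\subset\dots\subset Z_t$, with $\dim Z_k=k$, and a point $\alpha\in Z_0(\C)$ such that
$$\deg Z_k\leq CD_\nu^{t-k},\qquad h(Z_k)\leq CD_\nu^{t-k-1}T_\nu,\qquad |\theta-\alpha|\leq\exp(-D_\nu^tT_\nu/C).$$
\end{theorem}

The conjecture is stated in terms of the size of a Chow form, that is, the sum of its degree and its logarithmic height. This is comparable to $\deg Z+h(Z)$.

\begin{corollary}[The Laurent--Roy conjecture]\label{cor:LR}
For every $\theta\in\C^n$ there is a $c>0$ such that the following holds for infinitely many integers $T$. For each $0\leq k<n$, there is a variety $Z$ of dimension $k$ whose Chow form has size at most $T^{n-k}$, and
$$\dist(\theta,Z(\C))\leq\exp(-cT^{n+1}).$$
\end{corollary}

Our second main result produces the varieties $Z_k$, and does not involve $\theta$. For $a\geq1$, set
$$S_a(Z)=a\deg Z+h(Z).$$
Suppose that a variety $Y$ of codimension $p$ is a component of the zero set of $p$ integer polynomials, of degrees at most $D_i$ and logarithmic heights at most $aD_i$. The arithmetic B\'ezout inequality bounds $S_a(Y)$ by a constant multiple of $aD_1\cdots D_p$. We show that every $Y$ has equations for which this bound is sharp.

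\begin{theorem}\label{thm:converse}
There is a constant $C=C(n)$ such that the following hold for every variety $Y$ of dimension $j=n-p<n$ and every $a\geq1$.
\begin{enumerate}[(i)]
\item There are $f_1,\dots,f_p\in\Z[x_1,\dots,x_n]$ and $D_1,\dots,D_p\geq1$ such that $Y$ is an irreducible component of $\{f_1=\dots=f_p=0\}$ and
$$\deg f_i\leq D_i,\qquad \log\|f_i\|\leq aD_i,\qquad aD_1\cdots D_p\leq C\,S_a(Y).$$
\item There is a flag of varieties $Y=Z_j\subset\dots\subset Z_n=\A^n$, with $\dim Z_k=k$, such that
$$S_a(Z_k)\leq C\,S_a(X')^{\frac{l-k}{l-i}}S_a(X)^{\frac{k-i}{l-i}}$$
whenever $X'$ and $X$ are varieties containing $Y$, of dimensions $i<l$, and $i\leq k\leq l$.
\end{enumerate}
\end{theorem}

Here $\|f\|$ is the Euclidean norm of the coefficients of $f$. The choice $a=1+h(Y)/\deg Y$ gives $D_1\cdots D_p\leq 2C\deg Y$, so one system of equations is optimal for both degree and height. The statement for degrees alone goes back to Chardin--Philippon \cite{CP} and Walsh \cite{Walsh}.

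Both theorems rest on Theorem \ref{thm:hilbert}. It says that an arithmetic Hilbert function of $Y$ is computed, up to a constant and in every degree, by a single variety containing $Y$. As a result the logarithm of this function is essentially a Legendre transform of the logarithms of the least sizes of varieties containing $Y$, and Theorem \ref{thm:converse} amounts to inverting the transform. Massold \cite{Ma2} has given lower bounds for arithmetic Hilbert functions of components of complete intersections. Our argument is different, and uses a divisibility property of Chow forms.

The proof of Theorem \ref{thm:approx} also needs approximation by points, in the uniform form conjectured by Philippon. Having no published proof to cite, we include one as Theorem \ref{thm:points}. The contribution that we claim is Theorem \ref{thm:converse}, together with the approximation in positive dimensions that it yields.

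\section{Heights and arithmetic Hilbert functions}

In this section and the next, constants depend only on $n$. This includes those implicit in $\ll$, $\asymp$ and $O(\cdot)$.

For real $D\geq1$, let $R_D$ be the space of polynomials in $\Q[x_1,\dots,x_n]$ of degree at most $D$. Its dimension $N_D$ satisfies $\log N_D\leq nD$. We write $\cV(F)$ for the zero set of a family $F$ of polynomials, and $I(Z)$ for the ideal of $Z$. Let $v(x)=(x^\beta)_{|\beta|\leq D}$ be the vector of monomials. For integral $D$, its Euclidean norm satisfies
\begin{equation}\label{eq:veronese}
(n+1)^{-D}(1+|x|^2)^D\leq|v(x)|^2\leq(1+|x|^2)^D.
\end{equation}

\subsection{Preliminaries on heights}

We recall what we need from arithmetic intersection theory, referring to \cite{BGS} for details.

\subsubsection{Heights of varieties}
Let $\varphi_0=\frac12\log(1+|x|^2)$ and $dd^c=\frac{i}{\pi}\partial\bar\partial$. By a \emph{weight} we mean a plurisubharmonic function $\varphi$ on $\C^n$, invariant under complex conjugation, such that $\varphi-\varphi_0$ extends smoothly to $\pr^n(\C)$. A weight defines a semipositive metric on the line bundle $\cO(1)$ on $\pr^n_\Z$. We denote the result by $L_\varphi$, and put $L=L_{\varphi_0}$.

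Intersection numbers on a variety $Z$ of dimension $r$ are computed on its closure in $\pr^n_\Z$. In particular $h(Z)=(L^{r+1}|Z)$, which is nonnegative. An algebraic point $\alpha$ of degree $d$ defines a zero-dimensional variety $[\alpha]$ of degree $d$, and its absolute height is $h(\alpha)=h([\alpha])/d$. Similarly we put $h_\varphi(\alpha)=(L_\varphi|[\alpha])/d$.

We use three standard facts. Firstly, adding a function $u$ to one of the $r+1$ weights changes an intersection number by the integral of $u$ over $Z(\C)$ against the product of the other $r$ curvature forms.

Secondly, let $D$ be an integer and let $f\in R_D\setminus I(Z)$ have integer coefficients. Viewing $f$ as a section of $\cO(D)$, we have
\begin{equation}\label{eq:induction}
D\,(L\cdot L_\varphi^r|Z)=(L_\varphi^r|\divi f)-\int_{Z(\C)}(\log|f|-D\varphi_0)\,(dd^c\varphi)^r.
\end{equation}
The vertical components of $\divi f$ contribute nonnegatively. For $r\geq1$, the horizontal ones have total degree $D\deg Z$.

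Thirdly, let $W\subset\pr^n_\Q$ be integral of dimension $r$. Let $e_{\min}\leq e_{\mathrm{ess}}$ be the infimum and the essential minimum of $h_\varphi$ on $W(\overline\Q)$. Zhang's inequality \cite[Theorem 5.2]{Zh} gives
\begin{equation}\label{eq:zhang}
e_{\mathrm{ess}}+re_{\min}\leq (L_\varphi^{r+1}|W)/\deg W.
\end{equation}

\begin{definition}
For $T\geq D\geq1$, the \emph{$(D,T)$-size} of a variety $Z$ of dimension $r$ is
$$s_{D,T}(Z)=D^r\bigl(T\deg Z+Dh(Z)\bigr)=D^{r+1}S_{T/D}(Z).$$
\end{definition}

Suppose that $f\in R_D\setminus I(Z)$ has integer coefficients and $\log\|f\|\leq T$. By \eqref{eq:veronese} and \eqref{eq:induction}, every component $Z'$ of $Z\cap\cV(f)$ satisfies $\deg Z'\leq D\deg Z$ and $h(Z')\leq Dh(Z)+T\deg Z$. This gives the B\'ezout inequality
\begin{equation}\label{eq:bezout}
s_{D,T}(Z')\leq2s_{D,T}(Z).
\end{equation}

\subsubsection{Chow forms}
Let $W\subset\pr^{N-1}_\Q$ be integral, of dimension $r$ and degree $\delta$. Its primitive integral Chow form $\Phi$ is irreducible over $\Q$, and has degree $\delta$ in each of $r+1$ groups of $N$ variables. The height $h(W)$ equals the mean of $\log|\Phi|$ over the product of the unit spheres, plus $(r+1)\delta\sum_{i<N}\frac1{2i}$; see \cite{Ph1} and \cite[Section 4.3]{BGS}. By plurisubharmonicity, this mean is at most the logarithmic Mahler measure $\mathrm m(\Phi)$. Hence
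\begin{equation}\label{eq:chow}
h(W)\leq\mathrm m(\Phi)+(r+1)\delta(1+\log N).
\end{equation}

\subsubsection{Subspaces and lattices}
The height $h(J)$ of a subspace $J\subset\Q^N$ is the logarithm of the covolume of $J\cap\Z^N$, the zero lattice having covolume one. It is nonnegative, equals $h(J^\perp)$, and equals the absolute height of a Pl\"ucker vector of $J$ \cite{Sch}. Here and below, heights of vectors use Euclidean norms at the infinite places.

If $E$ is a coordinate subspace, then $h(J\cap E)\leq h(J)$. Indeed, the projection of $J\cap\Z^N$ to $E^\perp$ is an integral lattice, and so has covolume at least one.

The next lemma belongs to the theory of canonical filtrations of lattices \cite{Gr}.

\begin{lemma}\label{lem:lattice}
Let $\Lambda$ be a Euclidean lattice of rank at most $N$, and let $\Lambda_0$ have least covolume among its sublattices of all ranks. Then $\Lambda_0$ contains every vector of $\Lambda$ of norm less than one, and $\Lambda_0\otimes\Q$ is spanned by vectors of $\Lambda_0$ of norm at most $N$.
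\end{lemma}

\begin{proof}
The sublattice $\Lambda_0$ is primitive, and adjoining a new vector of norm less than one would decrease its covolume. This proves the first claim.

Every quotient of $\Lambda_0$ by a primitive sublattice has covolume at most one. By Minkowski's theorem we may therefore choose $b_1,b_2,\ldots\in\Lambda_0$ successively, until they span, so that the distance from $b_i$ to the span of its predecessors is positive and at most $\sqrt N$. After subtracting integer multiples of the predecessors, we have $|b_i|^2\leq N+(i-1)N/4\leq N^2$.
\end{proof}

\subsection{The arithmetic Hilbert function}

The following invariant measures the cost of vanishing on $Y$ for polynomials of degree $D$ and logarithmic height $T$.

\begin{definition}
For a variety $Y$ and $T\geq D\geq1$, set
$$\chi_Y(D,T)=\min_{J\subset I(Y)\cap R_D}\bigl(T\codim J+h(J)\bigr).$$
Here $J$ runs over $\Q$-subspaces, and the codimension is taken in $R_D$. We call a subspace attaining the minimum \emph{optimal} for $(Y,D,T)$.
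\end{definition}

We have $\chi_Y(D,T)\geq T$, since $1\notin I(Y)$, and $\chi_Y\leq\chi_Z$ when $Y\subset Z$. Intersecting $J$ with $R_{D'}$ shows that
\begin{equation}\label{eq:monotone}
\chi_Y(D',T')\leq(T'/T)\,\chi_Y(D,T)\qquad\text{for } D'\leq D,\ T'\geq T.
\end{equation}

\begin{lemma}\label{lem:optimal}
Let $J$ be optimal for $(Y,D,T)$. Then:
\begin{enumerate}[(i)]
\item $J$ contains every integer polynomial $f\in I(Y)\cap R_D$ with $\log\|f\|<T$;
\item $J$ is spanned by integer polynomials with $\log\|f\|\leq T+nD$;
\item $J\not\subset I(Z)$ for every variety $Z$ with $\chi_Z(D,T)>\chi_Y(D,T)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Give the integer points of $I(Y)\cap R_D$ the norm $e^{-T}\|\cdot\|$. The sublattice defined by $J$ has logarithmic covolume $T\codim J+h(J)-TN_D$, so $(i)$ and $(ii)$ follow from Lemma \ref{lem:lattice}. Statement $(iii)$ follows from the definition of $\chi_Z$.
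\end{proof}

The main result of the section is the following.

\begin{theorem}\label{thm:hilbert}
For every variety $Y$ and all $T\geq D\geq1$,
$$\chi_Y(D,T)\asymp\min_{Z\supset Y}s_{D,T}(Z),$$
where $Z$ runs over the varieties containing $Y$.
\end{theorem}

\subsection{The size of a component}

To prove the lower bound, we must control one component of a zero set without any information on the others. We begin with a local Nullstellensatz, which comes from the classical B\'ezoutian construction.

\begin{lemma}\label{lem:null}
Let $w$ be an isolated common zero of $f_1,\dots,f_n\in\C[x]$, each of degree at most $D$. There is an $e\in\C[x]$, with $\deg e\leq nD$ and $e(w)=1$, having the following property. For every $g\in\C[x]$ with $\deg g\leq D$ and $g(w)\neq0$, we may write
$$e=a_0g+\sum_{i=1}^na_if_i,\qquad\deg a_i\leq nD\quad(0\leq i\leq n).$$
\end{lemma}

\begin{proof}
Write $f_i(x)-f_i(y)=\sum_jA_{ij}(x,y)(x_j-y_j)$ with $\deg A_{ij}\leq D-1$, and put $B=\det(A_{ij})$. Let $\cO$ be the local ring of $\C[y]/(f_1,\dots,f_n)$ at $w$. Since
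$$f_i(y)=\sum_jA_{ij}(w,y)(y_j-w_j),$$
the element $B(w,y)$ generates the socle of the Artinian complete intersection $\cO$ \cite[Section 2.3]{BH}. In particular it is nonzero, and there is a linear form $\ell:\cO\to\C$ with $\ell(B(w,y))=1$.

By Cramer's rule, each $B\cdot(x_j-y_j)$ is a combination of the $f_i(x)$ in $\cO[x]$, with the cofactors of $(A_{ij})$ as coefficients. Thus
$$B\cdot(g(x)-g(y))=\sum_ib_if_i(x),$$
where $b_i\in\cO[x]$ has degree at most $nD$. As $g(y)$ is a unit of $\cO$, we obtain
$$B=g(y)^{-1}B\,g(x)-\sum_ig(y)^{-1}b_if_i(x).$$
We apply $\ell$ to the coefficients and take $e=\ell(B)$, which does not depend on $g$.
\end{proof}

\begin{proposition}\label{prop:component}
Let $D\geq1$ be an integer, $F\subset R_D$ a subspace, and $Z$ an irreducible component of $\cV(F)$. Let $J\subset I(Z)\cap R_{(n+1)D}$ be a subspace containing $F\cdot R_{nD}$, and let $\rho$ be its codimension in $R_{(n+1)D}$. Then for all $T\geq D$,
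$$s_{D,T}(Z)\ll\rho T+h(J).$$
\end{proposition}

\begin{proof}
By Minkowski's second theorem, there are independent integral linear forms $\phi_1,\dots,\phi_\rho$ on $R_{(n+1)D}$ which vanish on $J$ and satisfy $\prod_i\|\phi_i\|\leq\rho^{\rho/2}e^{h(J)}$. Put $\phi=(\phi_1,\dots,\phi_\rho)$ and $r=\dim Z$. For $g=(g_0,\dots,g_r)\in(R_D\otimes\C)^{r+1}$, consider the linear map
$$\mu_g:(R_{nD}\otimes\C)^{r+1}\to\C^\rho,\qquad(a_j)\mapsto\phi\Bigl(\sum_ja_jg_j\Bigr).$$
Let $q\leq\rho$ be its generic rank, and let $P(g)$ be a $q\times q$ minor, in the monomial basis, which is not identically zero. The entries of the $i$th row are integral linear forms in $g$, of $\ell^1$-norm at most $\sqrt{N_D}\,\|\phi_i\|$. Since $\|\phi_i\|\geq1$ and $\log\rho\ll D$, we have
\begin{equation}\label{eq:minor}
\deg P\leq\rho,\qquad\mathrm m(P)\leq h(J)+O(\rho D).
\end{equation}

Let $W$ be the image of the projective closure $\overline Z$ under the Veronese embedding of degree $D$, and let $\Phi$ be its Chow form. Thus $\Phi(g)=0$ exactly when the homogenisations of the $g_j$ have a common zero on $\overline Z(\C)$. We claim that $\Phi$ divides $P$.

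The pairs $(w,g)$, with $w$ such a common zero, form a vector bundle over $\overline Z(\C)$. Hence for a dense set of $g$ in $\{\Phi=0\}$ there is a common zero $w\in Z(\C)$ which is a smooth point of $Z$, lies on no other component of $\cV(F)$, and at which $dg_1,\dots,dg_r$ are independent on $T_wZ$. Fix such a $g$. Then $w$ is an isolated zero of the complex span of $F$ and $g_1,\dots,g_r$, and so of $n$ general elements of this span. Let $e$ be the polynomial given by Lemma \ref{lem:null} for these $n$ elements.

For $u\in\C$, put $g^u=(g_0+u,g_1,\dots,g_r)$. If $u\neq0$, then Lemma \ref{lem:null} and the inclusion $F\cdot R_{nD}\subset J$ show that $\phi(e)$ lies in the image of $\mu_{g^u}$. The augmented matrix $(\mu_{g^u}\,|\,\phi(e))$ therefore has rank at most $q$ for $u\neq0$, and hence also for $u=0$. On the other hand, $\phi(e)$ does not lie in the image of $\mu_g$, because $e(w)=1$ while $J$ and the $g_j$ vanish at $w$. So $\mu_g$ has rank less than $q$, and $P(g)=0$. As $\Phi$ is primitive and irreducible over $\Q$, it divides $P$ over $\Z$.

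Comparing degrees gives $(r+1)D^r\deg Z\leq\rho$. We also have $\mathrm m(\Phi)\leq\mathrm m(P)$, since a nonzero integer polynomial has nonnegative logarithmic Mahler measure. Finally, \eqref{eq:veronese} gives $D^{r+1}h(Z)\leq h(W)+O(D^{r+1}\deg Z)$. Together with \eqref{eq:chow} and \eqref{eq:minor}, this yields
$$D^{r+1}h(Z)\leq h(J)+O(\rho D),$$
and the result follows.
\end{proof}

We may now compute the Hilbert function.

\begin{proof}[Proof of Theorem \ref{thm:hilbert}]
We begin with the upper bound. Let $Z\supset Y$ have dimension $r$, put $J=I(Z)\cap R_D$, and let $\rho=\codim J$. Chardin's bound \cite{Ch} gives $\rho\leq\binom{\lfloor D\rfloor+r}{r}\deg Z$. By \eqref{eq:zhang}, the algebraic points with $h(\alpha)\leq h(Z)/\deg Z+1$ are dense in $Z$. Hence $J^\perp\otimes\overline\Q$ has a basis $v(\alpha_1),\dots,v(\alpha_\rho)$, with each $\alpha_i$ such a point. By Hadamard's inequality at every place,
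\begin{equation}\label{eq:upper}
\chi_Z(D,T)\leq\rho T+h(J^\perp)\leq\rho T+D\sum_ih(\alpha_i).
\end{equation}
Thus $\chi_Y(D,T)\leq\chi_Z(D,T)\ll s_{D,T}(Z)$.

We turn to the lower bound. If $D<(n+1)^{n+1}$, then $s_{D,T}(\A^n)\ll T\leq\chi_Y(D,T)$. Otherwise, for $0\leq i\leq n+1$, set
$$D_i=(n+1)^i\lfloor D/(n+1)^{n+1}\rfloor,\qquad T_i=T+i(nD+1),$$
and let $J_i$ be optimal for $(Y,D_i,T_i)$. Multiplication by a monomial preserves $\|\cdot\|$, so Lemma \ref{lem:optimal} gives $J_i\cdot R_{nD_i}\subset J_{i+1}$.

Let $r_i$ be the largest dimension of a component of $\cV(J_i)$ containing $Y$. These $n+2$ integers are nonincreasing and lie in $[0,n]$, so $r_i=r_{i+1}$ for some $i$. Let $Z\supset Y$ be a component of $\cV(J_{i+1})$ of this dimension. It is also a component of $\cV(J_i)$. Proposition \ref{prop:component}, with $F=J_i$ and $J=J_{i+1}$, and \eqref{eq:monotone} now give
\[
s_{D,T}(Z)\ll s_{D_i,T}(Z)\ll\chi_Y(D_{i+1},T_{i+1})\ll\chi_Y(D,T).\qedhere
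\]
\end{proof}

\section{A converse to the B\'ezout inequality}

In this section we prove Theorem \ref{thm:converse}. We fix $a\geq1$ and a variety $Y$ of dimension $j<n$.

\subsection{The slopes of a variety}

For $j\leq k\leq n$, let $\sigma_k$ be the least value of $S_a(Z)$ over the $k$-dimensional varieties $Z\supset Y$. Theorem \ref{thm:hilbert} then reads
\begin{equation}\label{eq:legendre}
\chi_Y(D,aD)\asymp\min_{j\leq l\leq n}D^{l+1}\sigma_l.
\end{equation}
Let $(\hat\sigma_k)$ be the largest log-convex sequence with $\hat\sigma_k\leq\sigma_k$ for all $k$. It satisfies
$$\hat\sigma_j=S_a(Y),\qquad\hat\sigma_n=S_a(\A^n)\asymp a,\qquad\hat\sigma_k\geq a.$$
We define the \emph{slopes} of $Y$ by $\tau_k=\hat\sigma_{k-1}/\hat\sigma_k$, so that $\tau_{j+1}\geq\dots\geq\tau_n\gg1$. The next result shows that polynomials of degree about $\tau_k$ separate $Y$ from every $k$-dimensional variety containing it.

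\begin{lemma}\label{lem:slopes}
There is a constant $M\geq1$ such that, for $j<k\leq n$, the number $E_k=M\tau_k$ is at least one and
$$\chi_Z(E_k,aE_k)>\chi_Y(E_k,aE_k)$$
for every variety $Z\supset Y$ of dimension $k$.
\end{lemma}

\begin{proof}
We have $E_k\geq1$ once $M$ is large. For $l\geq k$, log-convexity gives $\sigma_l\geq\hat\sigma_l\geq\tau_k^{k-l}\hat\sigma_k$. Every variety containing $Z$ contains $Y$ and has dimension at least $k$, so Theorem \ref{thm:hilbert} gives
$$\chi_Z(E_k,aE_k)\gg\min_{l\geq k}E_k^{l+1}\sigma_l\geq M^{k+1}\tau_k^{k+1}\hat\sigma_k.$$

Now let $\kappa=\min_lE_k^{l+1}\sigma_l$, with the minimum over $j\leq l\leq n$. The sequence $(\kappa E_k^{-l-1})_l$ is log-linear and lies below $(\sigma_l)$, so it lies below $(\hat\sigma_l)$. Taking $l=k-1$ and using \eqref{eq:legendre}, we find
$$\chi_Y(E_k,aE_k)\ll\kappa\leq E_k^k\hat\sigma_{k-1}=M^k\tau_k^{k+1}\hat\sigma_k.$$
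The implied constants do not depend on $M$, which proves the lemma.
\end{proof}

\subsection{Construction of the equations}

We now choose one equation for each slope.

\begin{proof}[Proof of Theorem \ref{thm:converse}]
We construct integer polynomials $g_n,g_{n-1},\dots,g_{j+1}\in I(Y)$ with
$$\deg g_k\leq E_k,\qquad\log\|g_k\|\ll aE_k,$$
such that every component of $\cV(g_n,\dots,g_k)$ containing $Y$ has dimension $k-1$.

Suppose $g_n,\dots,g_{k+1}$ have been chosen. The components of their zero set which contain $Y$ have dimension $k$, and their number $q$ is at most $E_n\cdots E_{k+1}\leq E_k^n$. Let $J$ be optimal for $(Y,E_k,aE_k)$. By Lemma \ref{lem:optimal}, it has a basis of integer polynomials $b_i$ with $\log\|b_i\|\leq(a+n)E_k$. By Lemmas \ref{lem:optimal} and \ref{lem:slopes}, the elements of $J$ vanishing on any one of the $q$ components form a proper subspace. A union of $q$ proper subspaces cannot contain all the sums $\sum c_ib_i$ with $c_i\in\{0,\dots,q\}$, and we take $g_k$ to be a sum outside it. The bound on $\log\|g_k\|$ is clear, and the assertion on dimensions follows from Krull's theorem.

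At the last step, $Y$ is a component of $\cV(g_n,\dots,g_{j+1})$. Moreover,
$$aE_n\cdots E_{j+1}=aM^{n-j}\hat\sigma_j/\hat\sigma_n\ll S_a(Y).$$
Multiplying the $E_k$ by a constant and relabelling gives $(i)$.

For $(ii)$, put $Z_n=\A^n$, and let $Z_{k-1}$ be a component of $Z_k\cap\cV(g_k)$ containing $Y$. Inductively, $Z_k$ is one of the $q$ components above, so $g_k\notin I(Z_k)$ and $\dim Z_{k-1}=k-1$. By \eqref{eq:bezout} we have $S_a(Z_{k-1})\ll\tau_kS_a(Z_k)$, and hence $S_a(Z_k)\ll\hat\sigma_k$ for all $k$. Log-convexity gives
$$\hat\sigma_k\leq\sigma_i^{\frac{l-k}{l-i}}\sigma_l^{\frac{k-i}{l-i}},$$
and we conclude since $\sigma_i\leq S_a(X')$ and $\sigma_l\leq S_a(X)$.
\end{proof}

\section{Approximation by subvarieties}

We fix $\theta\in\C^n$. Constants may now depend on $n$ and $|\theta|$. To apply Theorem \ref{thm:converse} we need a point at which to start the flag, and this is provided by the following statement.

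\begin{theorem}\label{thm:points}
Let $X$ be a variety with $\theta\in X(\C)$, and let $T\geq D\geq1$. There is an algebraic point $\alpha\in\C^n$ with
$$s_{D,T}([\alpha])\ll s_{D,T}(X),\qquad-\log|\theta-\alpha|\gg s_{D,T}([\alpha]).$$
\end{theorem}

We follow the strategy of successive intersections used in \cite{Ph2,Ma3}. The idea of passing to a containing variety of smaller size, when the Hilbert function is too small, also appears in \cite{Ma3}.

In the next three lemmas we fix $y\in\C^n$ with $|y-\theta|\leq1$, and put
$$\lambda(x)=\max(0,-\log|x-y|)\in[0,\infty].$$
We extend $\lambda$ by zero to the hyperplane at infinity. For an algebraic point $\alpha$, we write $\bar\lambda(\alpha)$ for the average of $\lambda$ over its conjugates.

\subsection{Small polynomials and their zeros}

We first use the Hilbert function to find a polynomial which is small at $y$.

\begin{lemma}\label{lem:small}
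Let $Y$ be a variety and let $T\geq D\geq1$. There is an integer polynomial $f\in R_D\setminus I(Y)$ with
$$\log\|f\|\leq(n+1)T,\qquad\log|f(y)|\leq-\tfrac12\chi_Y(D,T)+O(T).$$
\end{lemma}

\begin{proof}
For $U\geq0$, give the integer points of $R_D$ the Euclidean norm
$$\|f\|_*^2=e^{-2T}\|f\|^2+e^{2U}|f(y)|^2.$$
The real quadratic form $|f(y)|^2$ has rank at most two, and its eigenvalues are at most $e^{O(D)}$. The whole lattice therefore has logarithmic covolume less than $2U+C_0T-TN_D$, for a constant $C_0$. Any sublattice contained in $I(Y)$ has logarithmic covolume at least $\chi_Y(D,T)-TN_D$.

Take $2U=\chi_Y(D,T)-C_0T$. If this is negative, then $f=1$ will do. Otherwise, a sublattice of least covolume is not contained in $I(Y)$, and Lemma \ref{lem:lattice} gives an $f\notin I(Y)$ with $\|f\|_*\leq N_D\leq e^{nD}$.
\end{proof}

Such a polynomial has a zero whose conjugates are close to $y$ on average.

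\begin{lemma}\label{lem:average}
There is a constant $C_1\geq1$ with the following property. Let $Y$ be a variety of dimension $r\geq1$ with $y\in Y(\C)$. Let $A\geq1$, let $D\geq C_1A$ be an integer, and let $T\geq D$. Suppose that an integer polynomial $f\in R_D\setminus I(Y)$ and a real number $U$ satisfy
$$\log\|f\|\leq T,\qquad|f(y)|\leq e^{-U},\qquad AU\geq C_1s_{D,T}(Y).$$
Then $Y\cap\cV(f)$ contains an algebraic point $\alpha$ with
\begin{equation}\label{eq:average}
\bar\lambda(\alpha)\geq\frac{T+Dh(\alpha)}{2A}.
\end{equation}
\end{lemma}

\begin{proof}
Put $\eta=e^{-U}$ and $\varepsilon=A/D\leq1$, and define
$$\psi(x)=\varphi_0(x)-\tfrac12\log(\eta^2+|x-y|^2),\qquad\varphi(x)=\varphi_0(x)-\tfrac\varepsilon2\bigl(\psi(x)+\psi(\bar x)\bigr).$$
The function $\psi$ extends smoothly to $\pr^n(\C)$ and satisfies $-O(1)\leq\psi\leq\lambda+O(1)$. The function $\varphi$ is a convex combination of plurisubharmonic functions, so it is a weight.

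Suppose that no point satisfies \eqref{eq:average}. Every algebraic point $\alpha$ of $\divi f$, including those at infinity, then has
$$h_\varphi(\alpha)\geq h(\alpha)-\varepsilon\bar\lambda(\alpha)-O(1)\geq-O(T/D).$$
Applying \eqref{eq:zhang} to each horizontal component gives
$$(L_\varphi^r|\divi f)\geq-O(T\deg Y).$$
Since $\varphi\leq\varphi_0+O(1)$, we also have $(L\cdot L_\varphi^r|Y)\leq h(Y)+O(\deg Y)$.

We next estimate the integral in \eqref{eq:induction}. We have $\log|f|-D\varphi_0\leq T$ everywhere. On the ball $B$ of radius $\eta$ about $y$, the mean value inequality improves this bound to $-U+O(T)$. On the same ball,
$$dd^c\varphi\geq\tfrac\varepsilon4\,dd^c\log(\eta^2+|x-y|^2)\geq\tfrac{\varepsilon}{16}\,\eta^{-2}dd^c|x|^2.$$
Because $y\in Y(\C)$, Lelong's inequality gives $\int_{Y(\C)\cap B}(dd^c|x|^2)^r\geq(2\eta^2)^r$. The measure $(dd^c\varphi)^r$ on $Y(\C)$ has total mass $\deg Y$, and thus gives $B$ mass at least $(\varepsilon/8)^r$.

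Substituting these estimates into \eqref{eq:induction}, we obtain
$$(\varepsilon/8)^rU\leq Dh(Y)+O(T\deg Y).$$
Hence $AU\leq A^rU\ll s_{D,T}(Y)$, which is a contradiction if $C_1$ is large.
\end{proof}

\subsection{From the average to a single conjugate}

The next argument uses an interpolation determinant, in the manner of Laurent. Interpolation estimates are also used to single out a conjugate in \cite{Ph2}.

\begin{lemma}\label{lem:single}
For each $A\geq1$ there is a $c_A>0$ with the following property. If $T\geq D\geq1$ and $\alpha$ satisfies \eqref{eq:average}, then some conjugate $\alpha'$ of $\alpha$ satisfies
$$\lambda(\alpha')\geq c_A\,\chi_{[\alpha]}(D,T).$$
\end{lemma}

\begin{proof}
Let $\lambda_{\max}$ be the largest value of $\lambda$ on the conjugates of $\alpha$, which we may assume to be finite. Choose conjugates $\alpha_1,\dots,\alpha_\rho$ such that the $v(\alpha_i)$ form a basis of the span of the vectors $v(\alpha')$, where $\alpha'$ runs over all conjugates. Put $Q=T+Dh(\alpha)$. By \eqref{eq:upper}, we have $\chi_{[\alpha]}(D,T)\leq\rho Q$.

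Let $G$ be the Galois group of the normal closure of $\Q(\alpha)$ in $\C$. For $\gamma\in G$, set
$$\Gamma_\gamma=\sum_i\log|v(\gamma\alpha_i)|-\log|v(\gamma\alpha_1)\wedge\dots\wedge v(\gamma\alpha_\rho)|\geq0.$$
The nonzero vector $\bigwedge_iv(\alpha_i)$ has nonnegative height, and at each finite place its norm is at most the product of the norms of the $v(\alpha_i)$. Hence the average of $\Gamma_\gamma$ over $G$ is at most $\rho Dh(\alpha)$.

Fix $\gamma$, and order the points $\gamma\alpha_i$ as $x_1,\dots,x_\rho$ so that $\lambda_k=\lambda(x_k)$ is nonincreasing. Let $b_k$ be the least sum of the degrees of $k$ distinct monomials, so that $b_k\gg k^{1+1/n}$ for $k\geq2$. Expanding $v$ in a Taylor series about $y$ shows that the polynomial map
$$z\mapsto\bigwedge_{i\leq k}v\bigl(y+z(x_i-y)\bigr)$$
vanishes to order at least $b_k$ at the origin. If $\lambda_k>0$, its norm is at most $e^{O(kD)}$ on the disc $|z|\leq e^{\lambda_k}$. We apply the Schwarz lemma at $z=1$, and use $|v(x_i)|\geq1$ for $i\leq k$ and Hadamard's inequality for the remaining factors. This gives
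$$b_k\lambda_k\leq\Gamma_\gamma+O(\rho D),$$
which also holds when $\lambda_k=0$. Thus for every integer $k_0\geq1$,
$$\sum_k\lambda_k\leq k_0\lambda_{\max}+O\bigl(k_0^{-1/n}(\Gamma_\gamma+\rho D)\bigr).$$
Averaging over $G$ and using \eqref{eq:average}, we find
$$\frac{\rho Q}{2A}\leq k_0\lambda_{\max}+O\bigl(k_0^{-1/n}\rho Q\bigr).$$
Taking $k_0$ large in terms of $A$ proves the lemma.
\end{proof}

\subsection{Approximation by points}

We now combine the three lemmas.

\begin{proof}[Proof of Theorem \ref{thm:points}]
Multiplying $D$ and $T$ by a common bounded factor, we may assume that $D$ is an integer and $D\geq2n$. Write $s=s_{D,T}$, and call a variety $Z$ \emph{close} if $\dist(\theta,Z(\C))\leq e^{-s(Z)}$. Let $\sigma$ be the infimum of $s$ over the close varieties. As $X$ is close, we have $2n\leq T\leq\sigma\leq s(X)$. Choose a close variety $Y_0$ with $s(Y_0)\leq2\sigma$.

For $0\leq i\leq\dim Y_0$, we construct a variety $Y_i$ and a point $y_i\in Y_i(\C)$ with
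$$\dim Y_i=\dim Y_0-i,\qquad s(Y_i)\ll\sigma,\qquad|y_i-\theta|\leq(i+1)e^{-\sigma}.$$
The last of these points proves the theorem, since $(n+1)e^{-\sigma}\leq e^{-\sigma/2}$. The case $i=0$ holds by the choice of $Y_0$.

Suppose that $Y=Y_i$ has dimension $r\geq1$, and put $y=y_i$, so that $|y-\theta|\leq ne^{-\sigma}\leq1$. We claim that every variety $Z$ satisfies
\begin{equation}\label{eq:minimal}
\dist(y,Z(\C))\leq e^{-2s(Z)}\quad\Longrightarrow\quad s(Z)>\sigma/2.
\end{equation}
Indeed, if this failed we would have $\dist(\theta,Z(\C))\leq(n+1)e^{-2s(Z)}\leq e^{-s(Z)}$, and $Z$ would be a close variety of size less than $\sigma$.

Let $M$ be a large integer. Until it is fixed, implied constants are independent of $M$. By \eqref{eq:minimal}, every $Z\supset Y$ has $s(Z)>\sigma/2$, so Theorem \ref{thm:hilbert} gives $\chi_Y(MD,MT)\gg M^{r+1}\sigma$. Put $D'=MD$ and $T'=(n+1)MT$. Since $r\geq1$ and $\sigma\geq T$, for large $M$ Lemma \ref{lem:small} gives an integer polynomial $f\in R_{D'}\setminus I(Y)$ and a number $U$ with
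$$\log\|f\|\leq T',\qquad|f(y)|\leq e^{-U},\qquad U\gg M^{r+1}\sigma\gg s_{D',T'}(Y).$$
We may therefore choose $A\geq1$, independent of $M$, with $AU\geq C_1s_{D',T'}(Y)$.

For $M\geq C_1A$, Lemmas \ref{lem:average} and \ref{lem:single} apply with parameters $(D',T')$. Together with Theorem \ref{thm:hilbert}, they give an algebraic point $\alpha'$ of $Y\cap\cV(f)$ and a variety $Z\supset[\alpha']$ such that
$$\lambda(\alpha')\gg\chi_{[\alpha']}(D',T')\gg s_{D',T'}(Z)\geq Ms(Z).$$
We now fix $M$ so large that this forces $\lambda(\alpha')\geq2s(Z)$. By \eqref{eq:minimal} we have $s(Z)>\sigma/2$, and hence $|\alpha'-y|\leq e^{-\sigma}$.

Take $y_{i+1}=\alpha'$, and let $Y_{i+1}$ be a component of $Y\cap\cV(f)$ containing it. By \eqref{eq:bezout}, we have $s(Y_{i+1})\leq2s_{D',T'}(Y)\ll\sigma$. This completes the induction.
\end{proof}

\subsection{The Laurent--Roy conjecture}

We are now able to prove the approximation results of the introduction. Constants may depend on $\theta$.

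\begin{proof}[Proof of Theorem \ref{thm:approx}]
Let $X$ be the smallest variety containing $\theta$, which has dimension $t$. For each index $\mu$, apply Theorem \ref{thm:points} with parameters $(D_\mu,T_\mu)$, noting that $s_{D_\mu,T_\mu}(X)\ll D_\mu^tT_\mu$. We obtain a point $\alpha=\alpha_\mu$ for which $d=\deg[\alpha]$ and $H=h([\alpha])$ satisfy
$$d\leq C_2D_\mu^t,\qquad H\leq C_2D_\mu^{t-1}T_\mu,\qquad-\log|\theta-\alpha|\gg T_\mu d+D_\mu H,$$
for a constant $C_2$.

Let $\nu\leq\mu$ be the least index such that $d\leq C_2D_\nu^t$ and $H\leq C_2D_\nu^{t-1}T_\nu$. The points $\alpha_\mu$ converge to $\theta$, which is not algebraic. By Northcott's theorem, $\nu$ therefore tends to infinity with $\mu$. For large $\mu$, one of the two bounds fails at the index $\nu-1$, so $d\gg D_\nu^t$ or $H\gg D_\nu^{t-1}T_\nu$. In either case,
$$-\log|\theta-\alpha|\gg T_\nu d+D_\nu H\gg D_\nu^tT_\nu.$$

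Now put $a=T_\nu/D_\nu$, so that $S_a([\alpha])\ll aD_\nu^t$ and $S_a(X)\ll a$. To apply Theorem \ref{thm:converse}, we check that $\alpha$ may be taken on $X$. Let $P$ be one of a fixed finite set of integer generators of $I(X)$. Then $|P(\alpha)|\ll|\theta-\alpha|$. If $P(\alpha)\neq0$, Liouville's inequality gives $-\log|P(\alpha)|\ll d+H$. As $-\log|\theta-\alpha|\gg D_\mu(d+H)$, this is impossible once $D_\mu$ is at least a constant $K=K(\theta)$. We may assume from the outset that $D_\mu\geq K$ for all $\mu$, because replacing the two sequences by $(KD_\nu)$ and $(KT_\nu)$ only changes the constant in the conclusion. Thus $[\alpha]\subset X$.

Theorem \ref{thm:converse}$(ii)$, with $Y=X'=[\alpha]$, now gives a flag starting at $Z_0=[\alpha]$ with
$$a\deg Z_k+h(Z_k)\ll(aD_\nu^t)^{\frac{t-k}{t}}a^{\frac kt}=aD_\nu^{t-k}\qquad(0\leq k\leq t).$$
These are the required bounds on degree and height.
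\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:LR}]
If $\theta$ is algebraic, a fixed flag of varieties through $\theta$ works for all large $T$. Otherwise, let $1\leq t\leq n$ be the transcendence degree, and apply Theorem \ref{thm:approx} with $D_\nu=T_\nu=\nu$. For infinitely many $\nu$ we obtain a point $\alpha$ with
$$S_1([\alpha])\ll\nu^t,\qquad-\log|\theta-\alpha|\gg\nu^{t+1}.$$
By Theorem \ref{thm:converse}$(ii)$, with $Y=X'=[\alpha]$ and $X=\A^n$, this point lies on $k$-dimensional varieties $Z_k$ with $S_1(Z_k)\ll\nu^{t(n-k)/n}$. Put $T=\lceil C_3\nu^{t/n}\rceil$. If the constant $C_3$ is large, then for every $k<n$ the Chow form of $Z_k$ has size at most $T^{n-k}$. Finally $T^{n+1}\ll\nu^{t+t/n}\leq\nu^{t+1}$, which gives the bound on the distance.
\end{proof}

\begin{remark}
As in the conjecture, Theorem \ref{thm:approx} concerns infinitely many values of the parameters. One may ask whether Theorem \ref{thm:points} itself extends to each dimension $0<k<\dim X$. This would give, for \emph{every} $(D,T)$, a $k$-dimensional variety $Z$ with $s_{D,T}(Z)\ll s_{D,T}(X)$ and $-\log\dist(\theta,Z(\C))\gg s_{D,T}(Z)$. We do not prove this stronger statement.
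\end{remark}

\begin{thebibliography}{BGS94}

\bibitem[BGS94]{BGS} J.-B. Bost, H. Gillet and C. Soul\'e, \emph{Heights of projective varieties and positive Green forms}, J. Amer. Math. Soc. \textbf{7} (1994), 903--1027.

\bibitem[BH93]{BH} W. Bruns and J. Herzog, \emph{Cohen--Macaulay rings}, Cambridge University Press, 1993.

\bibitem[Cha89]{Ch} M. Chardin, \emph{Une majoration de la fonction de Hilbert et ses cons\'equences pour l'interpolation alg\'ebrique}, Bull. Soc. Math. France \textbf{117} (1989), 305--318.

\bibitem[CP99]{CP} M. Chardin and P. Philippon, \emph{R\'egularit\'e et interpolation}, J. Algebraic Geom. \textbf{8} (1999), 471--481.

\bibitem[Gra84]{Gr} D. Grayson, \emph{Reduction theory using semistability}, Comment. Math. Helv. \textbf{59} (1984), 600--634.

\bibitem[LR99]{LR1} M. Laurent and D. Roy, \emph{Sur l'approximation alg\'ebrique en degr\'e de transcendance un}, Ann. Inst. Fourier \textbf{49} (1999), 27--55.

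\bibitem[LR01]{LR2} M. Laurent and D. Roy, \emph{Criteria of algebraic independence with multiplicities and approximation by hypersurfaces}, J. Reine Angew. Math. \textbf{536} (2001), 65--114.

\bibitem[Mas07a]{Ma2} H. Massold, \emph{Diophantine approximation of non-algebraic points on varieties II: Explicit estimates for arithmetic Hilbert functions}, arXiv:0711.1667.

\bibitem[Mas07b]{Ma3} H. Massold, \emph{Diophantine approximation on varieties III: Approximation of non-algebraic points by algebraic points}, arXiv:0711.3645.

\bibitem[Phi91]{Ph1} P. Philippon, \emph{Sur des hauteurs alternatives I}, Math. Ann. \textbf{289} (1991), 255--283.

\bibitem[Phi00]{Ph2} P. Philippon, \emph{Approximations alg\'ebriques des points dans les espaces projectifs I}, J. Number Theory \textbf{81} (2000), 234--253.

\bibitem[RW97]{RW} D. Roy and M. Waldschmidt, \emph{Approximation diophantienne et ind\'ependance alg\'ebrique de logarithmes}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{30} (1997), 753--796.

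\bibitem[Sch67]{Sch} W. M. Schmidt, \emph{On heights of algebraic subspaces and diophantine approximations}, Ann. of Math. (2) \textbf{85} (1967), 430--472.

\bibitem[Wal04]{Wal} M. Waldschmidt, \emph{Open Diophantine problems}, Mosc. Math. J. \textbf{4} (2004), 245--305; arXiv:math/0312440.

\bibitem[Wal20]{Walsh} M. N. Walsh, \emph{The polynomial method over varieties}, Invent. Math. \textbf{222} (2020), 469--512.

\bibitem[Zha95]{Zh} S. Zhang, \emph{Positive line bundles on arithmetic varieties}, J. Amer. Math. Soc. \textbf{8} (1995), 187--221.

\end{thebibliography}

\end{document}
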